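\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\def\C{\mathbb{C}}
\def\D{\Delta}
\def\Im{\mathrm{Im}\,}
\def\vp{\varphi}
\def\ve{\varepsilon}
\def\Lev{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cV{\mathcal{V}}
\def\cD{\mathcal{D}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}

\title[Weakly pseudoconvex almost complex regions]{Fefferman's theorem for weakly pseudoconvex regions in almost complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that pseudo-biholomorphisms between pseudoconvex regions with plurisubharmonic defining functions, in almost complex manifolds of any dimension, are smooth up to the boundary. The boundaries may have infinite type and may contain pseudo-holomorphic curves. Between arbitrary pseudoconvex regions, we show that a pseudo-biholomorphism is smooth as soon as it is bi-H\"older. This gives Fefferman's theorem for regions of uniformly finite type. The proofs use neither the Bergman projection nor any nondegeneracy of the Levi form. They rest on maximum principles along almost tangent directions which the map itself produces.
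\end{abstract}

\maketitle

\section{Introduction}
By a theorem of Ch.~Fefferman \cite{Fe}, biholomorphisms between smooth bounded strictly pseudoconvex domains of $\C^n$ are smooth up to the boundary. S.~Bell and E.~Ligocka \cite{BL} deduced this from the regularity of the Bergman projection. Their argument covers two large classes of weakly pseudoconvex domains: those of finite type, by D.~Catlin \cite{Ca}, and those with a defining function plurisubharmonic on the boundary, by H.~Boas and E.~Straube \cite{BS}.

For almost complex structures, the strictly pseudoconvex case is due to B.~Coupet, H.~Gaussier and A.~Sukhov \cite{CGS,GS}. L.~Blanc-Centi \cite{BC} extended it to proper maps, by proving that their critical set is compact. Much less is available when the Levi form degenerates. F.~Bertrand \cite{Be} obtained a H\"older extension for domains of finite type with plurisubharmonic defining functions in real dimension four. K.~Diederich and A.~Sukhov \cite{DS} showed that, if the target has a plurisubharmonic defining function, an extension assumed to be $\mathcal{C}^2$ is a diffeomorphism. Neither of the usual methods applies here. There are in general no holomorphic functions, hence no Bergman projection, and the reflection principle requires the conormal bundle of the boundary to be totally real.

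Our purpose is to remove the strict pseudoconvexity, in every dimension. All manifolds, structures and defining functions are $\mathcal{C}^\infty$. Let $D=\{\rho<0\}$ be a relatively compact domain of $(M,J)$, with $d\rho\neq0$ on $\partial D$. We call $(D,J)$ a {\em pseudoconvex region} if the Levi form of $\rho$ is nonnegative on $T\partial D\cap JT\partial D$, and if some neighborhood of $\partial D$ carries a strictly plurisubharmonic function. The last condition is automatic in $\C^n$, and inside any strictly pseudoconvex region in the sense of \cite{BC}. Some global condition is needed even in complex manifolds, by examples of D.~Barrett \cite{Ba}.

\begin{theo}\label{T1}
Let $(D,J)$ and $(D',J')$ be pseudoconvex regions, each having a defining function which is plurisubharmonic inside the region near its boundary. Then every pseudo-biholomorphism $F:D\to D'$ extends to a $\mathcal{C}^\infty$ diffeomorphism from $\overline D$ to $\overline{D'}$.
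\end{theo}

We first prove that $F$ and $F^{-1}$ are H\"older continuous. Each region has a vector field tangent to the boundary and transverse to the complex tangent space. We identify the regions by $F$ and consider the bracket $Z$ of these two fields. Up to small errors, $Z$ and $JZ$ commute and preserve the distance to the boundary. They thus behave like the tangent fields of bounded entire curves, and a maximum principle forces $Z$ to be small. The terms due to non-integrability are controlled through the invariance of the Nijenhuis tensor.

The second half of the proof applies to all pseudoconvex regions.

\begin{theo}\label{T2}
A pseudo-biholomorphism $F$ between pseudoconvex regions extends to a $\mathcal{C}^\infty$ diffeomorphism of the closures if and only if $F$ and $F^{-1}$ are H\"older continuous with some positive exponent.
\end{theo}

Here a derivative of $F$ which grows too fast gives infinitesimal deformations of pseudo-holomorphic discs which are almost tangent to the boundary. By accumulating them we inflate a point into a disc of definite size, on which the maximum principle fails.

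Say that $(D,J)$ has {\em uniformly finite type} if there are $m,c>0$ such that
$$\sup_{\D}|\rho\circ u|\ge c\,|du_0|^m$$
for all $J$-holomorphic discs $u:\D\to D$ of diameter at most $c$. For pseudoconvex domains of $\C^n$ this is equivalent to finite D'Angelo type; the nontrivial implication follows from the plurisubharmonic functions constructed in \cite{Ca}.

\begin{cor}\label{C1}
Every pseudo-biholomorphism between pseudoconvex regions of uniformly finite type extends to a $\mathcal{C}^\infty$ diffeomorphism of the closures.
\end{cor}

\begin{cor}\label{C2}
For regions of the same dimension as in Theorem \ref{T1} or Corollary \ref{C1}, every proper pseudo-holomorphic map $D\to D'$ with compact critical set extends smoothly to $\overline D$.
\end{cor}

We do not treat maps which branch up to the boundary, and we do not decide whether the H\"older condition of Theorem \ref{T2} always holds.

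Several ingredients have classical origins. Plurisubharmonic weights with a large parameter were used for global regularity by J.~J.~Kohn \cite{Ko}, and the propagation of regularity along complex curves appears in \cite{HT}. The use of transverse discs and conormal lifts goes back to \cite{Le,Tu}. The inflation is carried out on shrinking discs, as in Ovsyannikov's proof of the Cauchy--Kovalevskaya theorem.

Section 2 collects identities and deformation results for discs. Section 3 compares the two boundary distances and gives the H\"older extension. Section 4 develops the inflation method, and Section 5 contains the proofs of the statements above.

\section{Preliminaries}
\subsection{Pseudoconvex regions}
We fix Hermitian metrics, and call pseudo-holomorphic discs simply {\em discs}. Set $d^cf=-df\circ J$ and $\Lev f(v)=dd^cf(v,Jv)$, so that $\triangle(f\circ u)=\Lev f(u_x)$ for a disc $u$. Let $L_V$ be the Lie derivative, and let $N(V,W)=[JV,JW]-J[JV,W]-J[V,JW]-[V,W]$ be the Nijenhuis tensor. Both $L_VJ$ and $N(V,\cdot)$ anticommute with $J$. Cartan's formulas give
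\begin{gather}
\Lev f(V)=V^2f+(JV)^2f+df(J[V,JV]),\label{levi}\\
dd^cf(JV,JW)-dd^cf(V,W)=df(JN(V,W)),\label{nij}\\
d\big((JV)f\big)+d^c(Vf)=\iota_Vdd^cf+df\circ L_VJ.\label{cartan}
\end{gather}

Let $(D,J)$ be a pseudoconvex region. Put $\delta=-\rho$ and $\Theta=dd^c\rho$. Near $\partial D$, pseudoconvexity implies
\begin{equation}\label{psc}
\Lev\rho(v)\ge-C|v|\big(|d\rho(v)|+|d\rho(Jv)|+|\rho||v|\big).
\end{equation}
Choose there a field $\nu$ with $\nu\delta=1$ and $(J\nu)\delta=0$, and put $T=J\nu$. Choose also finitely many fields $H$, permuted by $J$ up to sign, which span $\ker d\rho\cap\ker d^c\rho$. We call $\nu$, $T$ and the $H$ the {\em adapted fields}, and denote them by $e$ or $e_l$. We fix smooth forms $\sigma^l$ such that $V=\sum\sigma^l(V)e_l$ for all $V$. Complex numbers act on vectors through $J$, and $V^\perp\in\C$ is defined by $V=V^\perp\nu$ modulo the $H$. By (\ref{cartan}), every adapted field satisfies
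\begin{equation}\label{adapt}
d\rho\circ L_eJ=-\iota_e\Theta .
\end{equation}

Every unit vector near $\partial D$ is tangent to a disc of fixed radius with uniformly bounded derivatives \cite{NW}. On $\D_r=\{|\zeta|<r\}$, $\frac12\le r\le1$, write $d=r-|\zeta|$. A disc $u$ of diameter at most $\tau$, with values in a small compact neighborhood of $\partial D$, satisfies
\begin{equation}\label{cauchy}
|\nabla^ju|\le C_j\tau d^{-j}\qquad(j\ge1).
\end{equation}
For small $\tau$ this is the interior elliptic estimate \cite{Si}. The general case follows because these discs form a normal family. Otherwise Brody's reparametrization \cite{Br} would give a nonconstant entire curve, on which a strictly plurisubharmonic function would be bounded and subharmonic, hence constant.

\subsection{Deformations of discs}
Let $u$ be as in (\ref{cauchy}) with $\tau$ small, and let $D_u$ be the linearization of the equation $u_y=Ju_x$. A {\em Jacobi field} is a solution of $D_u\xi=0$. In a local complex frame made of $\nu$ and some of the $H$, we have up to a constant factor
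$$D_u\xi=\partial_{\bar\zeta}\xi+B\xi .$$
The real-linear map $B$ is given by the vectors $(L_eJ)u_x$, so $|B|\lesssim\tau/d$. We write $f\in\cO_\sigma(\mu)$ if $|\nabla^jf|\le C_j\mu d^{-\sigma-j}$ for all $j\ge0$.

\begin{lm}\label{disc}
Let $0<\sigma<1$, and let $\tau$ be small enough in terms of $\sigma$.
\begin{enumerate}
\item[(a)] If $f\in\cO_{\sigma+1}(\mu)$, then $D_uc=f$ has a solution $c\in\cO_\sigma(\mu)$ with $c(0)=0$. Every solution with $|c|\lesssim\mu d^{-\sigma}$ lies in $\cO_\sigma(\mu)$.
\item[(b)] For a smooth field $V$ and $P\in\{1,\zeta\}$, there is a Jacobi field $\xi=PV(u)+c$ with $c\in\cO_\sigma(\tau)$ and $c(0)=0$. If $PV=T$ and all $\Theta(e,u_x)$, $\Theta(e,u_y)$ are $O(\lambda)$, then $|c^\perp|\lesssim\lambda d^{-\sigma}$.
\item[(c)] If $\eta\in\cO_{1/4}(1)$ is a Jacobi field and $h>0$ is small, there is a disc on $\D_{r-h}$ given in a chart by $u+h\eta+c$, with $c(0)=0$ and $|c|+d|\nabla c|\lesssim h^2d^{-1/2}$.
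\end{enumerate}
\end{lm}

\begin{proof}
The operator
$$\mathcal{K}f(\zeta)=\frac1\pi\int_{\D_r}\frac{r^2-|t|^2}{r^2-\bar t\zeta}\,\frac{f(t)}{\zeta-t}\,dA(t)$$
is a right inverse of $\partial_{\bar\zeta}$. It maps $d^{-\sigma-1}L^\infty$ to $d^{-\sigma}L^\infty$: the part $|t-\zeta|<d(\zeta)/2$ is estimated directly, and the rest by \cite[1.4.10]{Ru}. Put $\mathcal{K}_0f=\mathcal{K}f-\mathcal{K}f(0)$. The equation $c=\mathcal{K}_0(f-Bc)$ is solved by iteration, and interior estimates bound the derivatives. This is (a).

For (b), take $f=-D_u(PV(u))\in\cO_1(\tau)$. Since $T$ is constant in the frame, in the case $PV=T$ we have $c=-\mathcal{K}_0(B\xi)$. Its first component is estimated by (\ref{adapt}).

For (c), the equation for $u+f$ reads $D_uf+Q(f)=0$, where $Q(f)$ consists of terms of the types $f\cdot f\cdot u_x$ and $f\cdot f_x$. Let $\chi$ be a cutoff equal to $1$ for $d\ge h$ and to $0$ for $d\le h/2$. We solve $D_uc=-\chi Q(h\eta+c)$ with the right inverse of (a), in the scale-invariant $\mathcal{C}^{1,1/2}$ norm with weight $d^{1/2}$. On the support of $\chi$, the function $h\eta+c$ has scale-invariant size $O(h^{3/4})$. So the iteration is a contraction of a ball of radius $Ch^2$.
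\end{proof}

\section{H\"older continuous extension}
Let $F:D\to D'$ be a pseudo-biholomorphism of pseudoconvex regions, and $G=F^{-1}$. We identify the two regions by $F$, and work on a small one-sided neighborhood $\Omega$ of the boundary. It carries two maps $z=\mathrm{id}:\Omega\to M$ and $w=F:\Omega\to M'$, the objects $\delta,\Theta,e$, and their analogues $\delta',\Theta',e'$. We embed $M$ and $M'$ in Euclidean spaces, so that $Vz$ and $Vw$ make sense for a vector $V$. Let $|V|_z$ and $|V|_w$ be its two lengths, and $\|V\|^2=|V|_z^2+|V|_w^2$. The sum of two strictly plurisubharmonic functions, one of $z$ and one of $w$, gives a function $\vp\ge1$ with
$$\Lev\vp(V)\gtrsim\|V\|^2 .$$
We consider two hypotheses, both symmetric in $D$ and $D'$:
\begin{itemize}
\item[(P)] $\rho$ and $\rho'$ are plurisubharmonic on $\Omega$;
\item[(H)] $F$ and $G$ are H\"older continuous, with an exponent $\alpha\in(0,1)$.
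\end{itemize}

\subsection{Comparison of the boundary distances}
\begin{prop}\label{dist}
Under {\rm(P)} or {\rm(H)}, we have $\delta\approx\delta'$. If one only assumes that $\delta|dF|\to0$ at the boundary, then $\delta'\gtrsim\delta^2$.
\end{prop}

\begin{proof}
Given $x$, put $\delta_0=\delta(x)$ and take a disc $\gamma$ in $M$ with $\gamma(i\delta_0)=x$ and $\gamma_y(i\delta_0)=\nu$. Then
\begin{equation}\label{normal}
\delta\circ\gamma=\Im\zeta+O(|\zeta-i\delta_0|^2).
\end{equation}
Restrict $\gamma$ to the round disc of small fixed radius $r_0$ centered at $i(r_0+\delta_0/2)$, and let $t$ be the distance to its boundary. There $\delta\circ\gamma\ge t/2$. By (\ref{psc}), the positive function $v=\delta'\circ\gamma$ satisfies
$$\triangle v\le C(a|\nabla v|+a^2v),$$
where $a$ is any bound for $|\nabla(w\circ\gamma)|$. Under (P) we may take $a=0$. Under (H) we may take $a=Ct^{\alpha-1}$, by (\ref{cauchy}).

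In both cases $b=t+t^{1+\alpha/2}$ satisfies the strict opposite inequality on a fixed annulus $0<t<t_0$ (take $\alpha=1/2$ under (P)). By properness, $v\ge cb$ on $\{t=t_0\}$ for a uniform $c>0$. As $v-cb$ has no negative interior minimum, $v\ge cb$ on the annulus. At $i\delta_0$ this gives $\delta'(x)\gtrsim\delta(x)$, and the converse follows by symmetry. For the last assertion, $ta$ is as small as we wish if $r_0$ is small, and we use $b=t^2$.
\end{proof}

\subsection{A calculus near the boundary}
Assume (P) or (H). The notation $O(\delta^{t-})$ means $O(\delta^{t-\ve})$ for every $\ve>0$. A function is {\em negligible} if it is $O(\delta^c)$ for some $c>0$. The exponent $c$ may decrease from line to line.

Let $\cA$ be the smallest algebra of functions on $\Omega$ which contains $1/\delta$ and the smooth functions of $(z,w)\in M\times M'$, and is stable under the fields $e$ and $e'$. An element of $\cA$ is {\em tame} if it is $O(\delta^{0-})$.

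\begin{lm}\label{symb}
If $f\in\cA$ is $O(\delta^t)$, then $ef$ and $e'f$ are $O(\delta^{t-1-})$, while $Hf$ and $H'f$ are $O(\delta^{t-\frac12-})$.
\end{lm}

\begin{proof}
At $x\in\Omega$, take a disc tangent to the given field. Restrict it to the radius $c\delta(x)$, or $c\delta(x)^{1/2}$ for $H$ and $H'$, and rescale it to a disc $u$ on $\D_1$. For small $c$ we have $\delta\circ u\approx\delta(x)$, and $z\circ u$, $w\circ u$ lie in charts and have bounded derivatives, by (\ref{cauchy}).

We claim that $\|f\circ u\|_{\mathcal{C}^j(\D_{1/2})}\le C_j\delta(x)^{-C}$ with $C$ independent of $j$. Interpolation with $|f\circ u|\lesssim\delta(x)^t$ then shows that the derivatives of $f\circ u$ are $O(\delta(x)^{t-})$, which proves the lemma.

The claim is clear for smooth functions of $(z,w)$. It holds for $1/\delta$, since the derivatives of $\delta\circ u$ are $O(\delta(x)^{1-})$ by interpolation. It remains to treat the vector $f_j$ of derivatives of order $j$ of $F$ along $u$, and likewise for $G$. Differentiating $dF\circ J=J'(F)dF$ and restricting to $u$, we get
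$$\partial_yf_j-J'(w\circ u)\partial_xf_j=A_jf_j+R_j .$$
Here $R_j$ is a polynomial in the $f_i$ and $\partial_xf_i$ with $i<j$. Its coefficients and the matrix $A_j$ have bounded derivatives. Since $f_j$ is bounded by a power of $1/\delta(x)$, by induction, interior estimates give the claim.
\end{proof}

Let $\cV$ be the set of sums of tame multiples of the fields $\delta e$, $\delta e'$ and of their iterated brackets. It is a Lie algebra, and $Vf=O(\delta^{t-})$ whenever $V\in\cV$ and $f\in\cA$ is $O(\delta^t)$. In particular the $\sigma^l(V)$ are tame. The identity
\begin{equation}\label{Jbr}
J[\delta e,V]=[\delta e,JV]-\delta(L_eJ)V-(V\delta)Je+\big((JV)\delta\big)e
\end{equation}
and its analogue for $e'$ show by induction that $J\cV=\cV$.

For $V\in\cV$, write $V\equiv0$ if there is $c>0$ such that $Vf$ and $(JV)f$ are $O(\delta^{t+c})$ whenever $f\in\cA$ is $O(\delta^t)$. This holds for $\delta H$, for $\delta H'$, and for negligible multiples of elements of $\cV$. By (\ref{Jbr}) it is preserved by brackets with $\delta e$ and $\delta e'$. Hence, if $\delta^mV$ lies in $\cV$ or is $\equiv0$, the same is true of $\delta^{m+1}[e,V]$ and $\delta^{m+1}[e',V]$. Finally, if $S$ is a smooth vector-valued tensor on $M$, and $V,W\in\cV$, then
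\begin{equation}\label{tensor}
\delta S(V,W)\equiv S(V,W)^\perp\,\delta\nu .
\end{equation}
The same holds for tensors with one argument, and for tensors on $M'$ with $\nu'$ in place of $\nu$.

The failure of H\"older continuity is measured by the bounded function
$$\kappa=\delta\,(|\nu'|_z+|\nu|_w).$$

\begin{lm}\label{parallel}
If $A$ and $C$ are tame complex functions and $A\,\delta\nu'\equiv C\,\delta\nu$, then $A\kappa$ and $C\kappa$ are negligible.
\end{lm}

\begin{proof}
Applying the relation to $z$ and $w$ shows that $A\delta|\nu'|_z$ and $C\delta|\nu|_w$ are negligible. Applying the relation and its image under $J$ to $\delta'$ gives $|A|\lesssim|C|\delta^{-\ve}+\delta^c$ for every $\ve>0$. Using $\delta$ instead, we get the same inequality with $A$ and $C$ exchanged.
\end{proof}

Under (P), the $J$-invariant part of $\Theta$ satisfies the Cauchy--Schwarz inequality. For $V\in\cV$, formula (\ref{levi}) gives $\Lev\rho(V)=O(\delta^{1-})$. So $\Theta(e,V)+\Theta(Je,JV)$ is negligible, and (\ref{nij}) yields
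\begin{equation}\label{thetaN}
\Theta(e,V)=-\tfrac12d\rho(JN(e,V))+O(\delta^c),\qquad V\in\cV .
\end{equation}

\begin{lm}\label{theta}
Under {\rm(P)} or {\rm(H)}, the functions $\Theta(e,\delta e')$ and $\Theta'(e',\delta e)$ are negligible.
\end{lm}

\begin{proof}
Under (H) this is clear. Assume (P). The tensor $N$ is smooth on both $M$ and $M'$. So (\ref{tensor}) applies twice:
$$A\,\delta\nu'\equiv\delta^2N(e,e')\equiv C\,\delta\nu,\qquad C=N(e,\delta e')^\perp .$$
Now $|C|\lesssim\delta|e'|_z\lesssim\kappa+\delta^c$. By Lemma \ref{parallel}, $C^2$ is negligible, and (\ref{thetaN}) concludes. The other function is treated symmetrically.
\end{proof}

\subsection{The level sets are almost parallel}
\begin{prop}\label{level}
Under {\rm(P)} or {\rm(H)}, the functions $T\delta'$ and $T'\delta$ are negligible.
\end{prop}

\begin{proof}
Fix $x$, put $\delta_0=\delta'(x)$, and take a disc $\gamma$ in $M'$ satisfying the analogue of (\ref{normal}). Let $R=\delta_0^{-\lambda}$ with $\lambda>0$ small, and $s=\pm\delta_0R^{-1/2}$. Below, the exponents $c$ do not depend on $\lambda$. The flow $\Phi_s$ of $T$ preserves $\delta$. Consider
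$$v=\delta'\circ\Phi_s\circ\gamma-\Im\zeta$$
on $U^+=\{|\zeta|\le2R\delta_0,\ \Im\zeta\ge\delta_0/2R\}$, and let $U=\{|\zeta|<R\delta_0,\ \Im\zeta>\delta_0/R\}$. Since $T\delta'$ is tame, $|v|\le\delta_0$ on $U^+$. Also $v\ge-\Im\zeta$.

We claim that, for a small fixed $\varrho$ and every $\zeta_1\in U$,
\begin{equation}\label{mean}
v(\zeta_1)\ge\frac1{2\pi}\int_0^{2\pi}v(\zeta_1+\varrho e^{i\theta}\Im\zeta_1)\,d\theta-\delta_0^{1+c}.
\end{equation}
Indeed, $g(\zeta)=\gamma(\zeta_1+2\varrho\zeta\,\Im\zeta_1)$ is a disc on $\D_1$ of diameter $O(\varrho)$ in $M$. Its derivatives $g_x,g_y$ are bounded combinations of the $\delta e'$. By Lemmas \ref{theta} and \ref{disc}(b), it has a Jacobi field $\xi$ such that $(\xi-T)^\perp=O(\delta_0^c)$ on $\D_{3/4}$. Lemma \ref{disc}(c) gives there a disc
$$\tilde g=g+s\xi+O(s^2)=\Phi_s\circ g+s(\xi-T)+O(s^2).$$
Along the segment from $\Phi_s\circ g$ to $\tilde g$, the function $\delta$ varies by $O(\delta_0^{1+c})$, so it stays comparable to $\Im\zeta_1$. As $e\delta'$ is tame and $H\delta'=O(\delta^{\frac12-})$, we obtain
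$$\delta'\circ\tilde g=\delta'\circ\Phi_s\circ g+O(\delta_0^{1+c}).$$
Under (P), $\delta'\circ\tilde g$ is superharmonic. Under (H), $w\circ\tilde g$ has diameter $O(\delta_0^c)$, while $\delta'\circ\tilde g$ and, by interpolation, its gradient are $O(R\delta_0^{1-})$. So (\ref{psc}) gives $\triangle(\delta'\circ\tilde g)\le\delta_0^{1+c}$ on $\D_{1/2}$. This proves (\ref{mean}).

Let $h$ be twice the harmonic measure of $\{t\in\mathbb{R}:|t|\ge R\delta_0\}$ in the upper half-plane. Then $h\ge1$ for $|\zeta|\ge R\delta_0$, and $h(i\delta_0)\lesssim1/R$. For large $C$, the function
$$v+\delta_0h+\delta_0/R+CR^2\delta_0^{c-1}\big(4R^2\delta_0^2-(\Im\zeta)^2\big)$$
strictly exceeds its means on the circles in (\ref{mean}), and it is nonnegative on $U^+\setminus U$. It is therefore nonnegative. If $5\lambda<c$, we get $v(i\delta_0)\ge-C\delta_0/R$. On the other hand, Lemma \ref{symb} gives
$$v(i\delta_0)=s\,T\delta'(x)+O(s^2\delta_0^{-1-}).$$
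Using both signs of $s$, we find $T\delta'(x)=O(\delta_0^{\lambda/2-})$. The case of $T'\delta$ is symmetric.
\end{proof}

\subsection{The commutator of the two flows}
\begin{prop}\label{holder}
Hypothesis {\rm(P)} implies {\rm(H)}.
\end{prop}

\begin{proof}
Set $Z=[T,T']$ and $E=[Z,JZ]$.

\smallskip\noindent{\em Step 1: $Z$ and $JZ$ almost preserve $\delta$.} We have
\begin{equation}\label{JZ}
JZ=-[\nu,T']+(L_{T'}J)T,\qquad \delta^2(L_{T'}J)T\equiv0,
\end{equation}
where the second relation follows from (\ref{adapt}), (\ref{tensor}) and Lemma \ref{theta}. Since $Z\delta=T(T'\delta)$ and $[\nu,T']\delta=\nu(T'\delta)$, Proposition \ref{level} gives
\begin{equation}\label{Zdelta}
|Z\log\delta|+|(JZ)\log\delta|\lesssim\delta^{c-2}.
\end{equation}

\smallskip\noindent{\em Step 2: $Z$ and $JZ$ almost commute.} By Lemmas \ref{symb} and \ref{theta},
$$\Theta(e,Z)=T\big(\Theta(e,T')\big)-(L_T\Theta)(e,T')-\Theta([T,e],T')=O(\delta^{c-2}).$$
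By (\ref{thetaN}), used for $e$ and $Je$, the same bound holds for $N(e,Z)^\perp$, and then for $\Theta(e,JZ)$. Thus
$$\delta^3N(T,Z)\equiv0,\qquad\delta^3(L_TJ)Z\equiv0,$$
and by symmetry the same is true with $T'$ in place of $T$.

We have $E=(L_ZJ)Z$ and $L_Z=L_TL_{T'}-L_{T'}L_T$. Moreover $(L_TS)Z=[T,SZ]-S[T,Z]$ for any endomorphism field $S$. Hence
\begin{equation}\label{E}
\delta^4E\equiv\delta^4(L_TJ)[T',Z]-\delta^4(L_{T'}J)[T,Z]\equiv A_1\delta\nu+A_2\delta\nu'
\end{equation}
with $A_1,A_2$ tame. Now take the bracket of $N(T',Z)$ with $T$. As $N(Z,Z)=0$, we obtain
$$\delta^4N(T',[T,Z])\equiv-\delta^4(L_TN)(T',Z).$$
By (\ref{tensor}), the left side is $\equiv A\delta\nu'$ and the right side is $\equiv C\delta\nu$, with $A,C$ tame. So $A\kappa$ is negligible by Lemma \ref{parallel}. The primed versions of (\ref{adapt}) and (\ref{thetaN}) give $|A_2|\lesssim|A|+\delta^c$. Therefore $A_2\kappa$ is negligible, and so is $A_1\kappa$ by symmetry. In particular $\|E\|\lesssim\delta^{c-4}$.

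If $f,g$ are tame and $fg$ is negligible, then $fVg$ is negligible for all $V\in\cV$, because
$$(fVg)^2=fVg\cdot V(fg)-fg\cdot Vf\cdot Vg .$$
We apply this twice, with $f=A_1$ or $A_2$, and $g$ a component of $\delta T'z$ or $\delta Tw$; these are $O(\kappa)$. Up to negligible functions, $\delta^2Zz=\delta T(\delta T'z)$ and $\delta^2Zw=-\delta T'(\delta Tw)$. So (\ref{E}) shows that $E(Zz)$ and $E(Zw)$ are $O(\delta^{c-6})$.

\smallskip\noindent{\em Step 3: the maximum principle.} Let $\nabla$ be the canonical Hermitian connection of $M\times M'$, whose torsion vanishes on pairs $(V,JV)$ \cite{Ga}. We pull it back by $(z,w)$. Step 2 and Lemma \ref{symb} give
$$\|\nabla_ZE\|+\|\nabla_{JZ}E\|+\|\nabla_EZ\|\lesssim\delta^{c-6}.$$
With $X=\nabla_ZZ=O(\delta^{-4-})$, we have $\nabla_{JZ}Z=JX-E$. If $\mathcal{R}$ is the curvature, it follows that
$$\nabla_Z\nabla_ZZ+\nabla_{JZ}\nabla_{JZ}Z=J\big(\mathcal{R}(JZ,Z)Z-\nabla_ZE-\nabla_EZ\big)-\nabla_{JZ}E .$$
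Put $f=\|Z\|^2$ and $\square=Z^2+(JZ)^2$. Then
\begin{gather*}
\square f\ge4\|X\|^2-Cf^2-C\delta^{c-8},\\
(Zf)^2+\big((JZ)f\big)^2\le f\,(4\|X\|^2+C\delta^{c-8}).
\end{gather*}
Together with (\ref{levi}) this gives, where $f\ne0$,
\begin{equation}\label{bochner}
\square\log f\ge-Cf-C\delta^{c-8}/f,\qquad\square\vp\ge C^{-1}f-C\delta^{c-4}.
\end{equation}

Fix $t>C^2$ and $0<\alpha<c/4$, where $c<1$ is valid in all these estimates. Let $W=\delta^{\alpha-2}+\ve\delta^{-3}$. By (\ref{Zdelta}), $\square\log W=O(\delta^{c-4})$ uniformly in $\ve>0$. The function $fe^{t\vp}/W^2$ tends to $0$ at the boundary. Suppose that its supremum is unbounded as $\ve\to0$. Its maximum points then tend to the boundary, and satisfy $f\ge\delta^{2\alpha-4}$. At these points (\ref{bochner}) gives $f\lesssim\delta^{c-2\alpha-4}$, a contradiction. Hence $\|Z\|\lesssim\delta^{\alpha-2}$.

By (\ref{JZ}), $\nu(T'z)=[\nu,T']z+T'(\nu z)=O(\delta^{\alpha-2})$. Integrating along $\nu$, we get $|\nu'|_z=|T'|_z\lesssim\delta^{\alpha-1}$. Since $|H'|_z=O(\delta^{-\frac12-})$, this shows that $|dG|\lesssim\delta^{\alpha-1}$. The same holds for $dF$, and the Hardy--Littlewood lemma gives (H).
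\end{proof}

\section{The inflation method}
We no longer assume (P). We suppose that $F$ and $G$ are of class $\mathcal{C}^{\alpha'}$ up to the boundary for some $\alpha'>\alpha$, and aim to show that they are $\mathcal{C}^\gamma$. Here $0<\alpha<\gamma$ are not integers, $k=\lceil\gamma\rceil$, and one of the following holds:
\begin{equation}\label{cases}
\begin{array}{ll}
\text{(a)}&\gamma<1\text{ and }\gamma\le2\alpha;\\
\text{(b)}&\alpha=7/8\text{ and }\gamma=9/8;\\
\text{(c)}&\alpha>1\text{ and }\gamma\le\min(2\alpha-1,\alpha+1).
\end{array}
\end{equation}
Put $m_j=1+\delta^{\alpha-j}$. In all cases $m_im_j\lesssim m_{i+j}$, and for $l\ge k$,
\begin{equation}\label{lower}
m_{l-1}\lesssim\delta^{\gamma-l},\qquad m_im_j\lesssim\delta^{\gamma-l}\quad(i,j\ge1,\ i+j\le l).
\end{equation}
Terms estimated by (\ref{lower}) will be called {\em of lower order}.

From now on $\nabla$ is a fixed smooth connection on $M'$. Thus $\nabla^je$ is a derivative of the field $F_*e$ on $D'$. We have
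\begin{equation}\label{apriori}
|\nabla^jG|\lesssim m_j,\qquad\|\nabla^je\|\lesssim m_{j+1}.
\end{equation}
For $\alpha>1$ this follows from interior estimates and the chain rule. For $\alpha<1$ it follows from Lemma \ref{symb}: the derivatives of $e$ in a chart of $M'$ are iterated brackets, and the first derivatives of $z$ and $w$ are $O(\delta^{\alpha'-1})$, where we may assume $\alpha'<1$.

\subsection{The conormal components}
The functions $\omega_e=e\rho'$ involve one derivative of $F$. We show that they are nevertheless as regular as $G$. By (\ref{cartan}),
\begin{equation}\label{omega}
d\omega_{Je}+d^c\omega_e=\beta_e,\qquad\beta_e=\iota_e\Theta'+\sum_l\omega_{e_l}\,\sigma^l\circ L_eJ .
\end{equation}
The forms $\sigma^l\circ L_eJ$ are pull-backs by $G$ of smooth forms. Let $\cD$ be the trace of $dd^c$ on $M'$. It is elliptic, has no term of order zero, and $\cD\omega_e=\mathrm{tr}\,d\beta_e$. For $e\neq\nu$, the function $\omega_e$ tends to $0$ at the boundary, by Lemma \ref{symb} and Proposition \ref{level}. The derivatives of $\omega_\nu$ are given by (\ref{omega}) with $e=T$.

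We use the following weighted Schauder estimate for the Dirichlet problem on a collar of $\partial D'$ \cite{GH}. Let $0<p<k$ be a non-integer. If $f$ is supported near $\partial D'$ and $|\nabla^{k-1}f|\le\delta^{p-k-1}$, then $\cD Q=f$ has a unique continuous solution with zero boundary values, and $|\nabla^kQ|\lesssim\delta^{p-k}$. This holds for any integer $k>p$.

If $\alpha<1$, the $\omega_e$ are tame, so $|\nabla^j\beta_e|\lesssim m_{j+1}$ by Lemma \ref{symb}. If $\alpha>1$, the same bound follows from (\ref{apriori}). The Schauder estimate with $p=\alpha$, applied after a cutoff, gives
\begin{equation}\label{omega0}
|\nabla^j\omega_e|\lesssim m_j\qquad(j\ge0).
\end{equation}

For small $\ve>0$ define
$$W(t)=t^{\gamma-k}+\ve t^{\alpha-k}.$$

\begin{lm}\label{schauder}
Let $Q$ be smooth in $D'$, supported near $\partial D'$, and tend to $0$ at $\partial D'$. If $|\nabla^j\cD Q|\le W(\delta)\delta^{k-2-j}$ for $j=k-1,k$, then $|\nabla^kQ|\lesssim W(\delta)$ uniformly in $\ve$.
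\end{lm}

\begin{proof}
Define $\delta_*$ by $\delta_*^{\gamma-\alpha}=\ve$. Let $f_1$ be the composition of $\cD Q$ with the flow of $\nu'$ at time $\delta_*$, and let $f_2=\cD Q-f_1$. Then $|\nabla^{k-1}f_1|\lesssim\delta^{\gamma-k-1}$. We also have $|\nabla^{k-1}f_2|\lesssim\ve\delta^{\alpha-k-1}$. This is immediate for $\delta\le\delta_*$, and for $\delta\ge\delta_*$ the mean value theorem gives the smaller bound $\delta_*\delta^{\gamma-k-2}$. Apply the Schauder estimate to $f_1$ with $p=\gamma$, and to $f_2$ with $p=\alpha$.
\end{proof}

\subsection{The extremal quantity}
Let $\psi=e^{K\vp}$, with $K$ large. Set
$$q=\max_e\max_{|v|_w=1}\|\nabla^ke(v,\dots,v)\|,$$
and define $q'$ by exchanging the two regions. By (\ref{apriori}), the number
$$S=\sup_\Omega\ e^\psi\max\left(\frac{\delta'q}{W(\delta')},\frac{\delta q'}{W(\delta)}\right)$$
is finite. Put $\mu=Se^{-\psi}W(\delta')/\delta'$, so that $q\le\mu$.

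\begin{lm}\label{top}
There is $C$, independent of $K$ and $\ve$, such that
$$|\nabla^{k-1}e|_w+|\nabla^kG|+|\nabla^k\omega_e|\le C\delta\mu+C_K\delta^{\gamma-k},$$
where $C_K$ is independent of $\ve$. The symmetric estimates also hold.
\end{lm}

\begin{proof}
Let $\mathcal{B}$ denote any bound of the stated form. As $\psi$ is continuous up to the boundary, there is a smooth function $\chi$ on $\overline{D'}$, supported near $\partial D'$, which is within a factor $2$ of $e^\psi$ close to $\partial D'$. We have
$$|\nabla(\chi\nabla^{k-1}e)|_w\lesssim SW(\delta)/\delta+C_Km_k .$$
Integration along $\nu'$ gives $|\nabla^{k-1}e|_w\le\mathcal{B}$. Symmetrically, the derivatives of order $k-1$ on $D$ of the fields $X=G_*e'$ are bounded by $\mathcal{B}$.

Now $dG(e')=X\circ G$. In case (a) this is the estimate for $\nabla^kG$. In case (c) we use the chain rule. The term containing $k-1$ derivatives of $X$ is bounded by $\mathcal{B}$, since $dG$ is bounded. The others are $O(m_{j+1}m_{k-j})=O(\delta^{\gamma-k})$, with $1\le j\le k-2$. In case (b) we must differentiate $X$ in a direction $dG(v)$, $|v|_w=1$. The normal component of this vector is bounded, by the symmetric form of (\ref{omega0}). Its components along the $H$ are $O(\delta^{\alpha-1})$, and the derivatives of $X$ along the $H$ are $O(\delta^{\alpha-3/2})$ by Lemma \ref{symb}. Since $2\alpha-5/2\ge\gamma-2$, we again get $|\nabla^2G|\le\mathcal{B}$.

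The map $G$ and the fields $F_*e$ satisfy the first order elliptic systems
$$dG\circ J'=J(G)\,dG,\qquad L_{F_*e}J'=\sum_l G^*(\sigma^l\circ L_eJ)\otimes F_*e_l .$$
Differentiate the first $k$ times and the second $k-1$ times. All terms outside the principal parts are of lower order, and so are their derivatives. Interior estimates on balls of radius $c\delta$ thus give
$$|\nabla^{k+i}G|+|\nabla^{k-1+i}e|_w\le\delta^{-i}\mathcal{B}\qquad(i=1,2).$$
With (\ref{omega0}), we obtain $|\nabla^{k-1+i}\beta_e|\le\delta^{-i}\mathcal{B}$ for $i=1,2$. For $e\ne\nu$ we apply Lemma \ref{schauder} to $\chi\omega_e$; the terms in which $\chi$ is differentiated are of lower order, and are handled by the Schauder estimate with $p=\gamma$. For $e=\nu$ we use (\ref{omega}).
\end{proof}

If $S$ stays bounded as $\ve\to0$ for some $K$, Lemma \ref{top} shows that $F$ and $G$ are $\mathcal{C}^\gamma$. {\em In the rest of this section we assume that $S\to\infty$.} For small $\ve$ the term $C_K\delta^{\gamma-k}$ is then absorbed by $\delta\mu$.

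Exchanging the regions if necessary, we find along a sequence $\ve\to0$ a point $x_0$, an adapted field $e$ and a unit vector $v$ such that
$$Z_0=\nabla^ke(v,\dots,v)\quad\text{satisfies}\quad\|Z_0\|=(1-o(1))\mu(x_0).$$
The point $x_0$ tends to the boundary. We denote by $\delta_0,\mu_0,\psi_0$ the values of $\delta',\mu,\psi$ at $x_0$. Note that
\begin{equation}\label{small}
\delta_0^{\gamma-k-1}=o(\mu_0).
\end{equation}

\subsection{Almost tangent Jacobi fields}
Let $\Lambda$ be a large constant, to be chosen before $K$, and set
$$b=Ke^{K\vp(x_0)},\qquad\tau=\Lambda/b .$$
For large $K$, both $\tau$ and $K\tau$ are small. For fixed $K$, $\tau$ is bounded below as $\ve\to0$. So errors $o(1)$ may be counted as $O(\tau)$.

At points whose images under $z$ and $w$ are within $\tau$ of those of $x_0$, we have $|\psi-\psi_0|\le C_1\Lambda$. Fix $\sigma>0$ small in terms of $k$, and then $d_0\in(0,1/4)$ with $d_0^{-\sigma}\ge e^{C_1\Lambda}$. A disc $u:\D_r\to\Omega$, $\frac12\le r\le1$, with $u(0)=x_0$ is called {\em admissible} if:
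\begin{itemize}
\item $z\circ u$ and $w\circ u$ stay within $\tau$ of their centers;
\item $|\delta'\circ u-\delta_0|\le\tau\delta_0$;
\item $|\psi\circ u-\psi_0|\le1$ on $\D_{r-d_0}$.
\end{itemize}
By the choice of $d_0$, such a disc satisfies $\mu\circ u\lesssim\mu_0d^{-\sigma}$, with a constant independent of $\Lambda$ and $K$.

\begin{prop}\label{jacobi}
For small $\ve$, every admissible disc $u$ has Jacobi fields $\eta$ and $\tilde\eta$ such that
\begin{gather}
\eta(0)=0,\qquad\|\eta_x(0)-Z_0\|\le C\tau\mu_0,\label{j1}\\
\|\eta\|\le C\mu_0d^{-1/4},\qquad|d\delta'(\eta)|\le C\delta_0\mu_0d^{-1/4},\label{j2}\\
\|\tilde\eta(0)\|\ge(1-C\tau)\mu_0,\qquad\|\tilde\eta\|\le\mu\circ u+C\tau\mu_0d^{-1/4}.\label{j3}
\end{gather}
The constant $C$ does not depend on $\Lambda$, $K$, $\ve$ or $u$.
\end{prop}

\begin{proof}
We work in charts, and evaluate the $m_j$ at $\delta_0$. We write $\cO$ for $\cO_{i\sigma}$, where $i$ is an integer bounded in terms of $k$. Our choice of $\sigma$ is such that all these exponents are at most $1/4$.

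Lemma \ref{disc} allows us to solve successively for the coefficients of
$$u_s=w\circ u+su_1+\dots+s^ku_k,$$
so that $u_s$ satisfies the disc equation modulo $s^{k+1}$, with $u_1(0)=v$, $u_1-v\in\cO(\tau)$ and $u_j\in\cO(1)$. Then $g_s=G\circ u_s$ satisfies the disc equation in $M$ modulo $s^{k+1}$. Its Taylor coefficients satisfy
\begin{equation}\label{coeff}
g_j\in\cO(m_j)\quad(1\le j\le k),\qquad g_k\in\cO(\delta_0\mu_0).
\end{equation}
Indeed, the pointwise bounds come from (\ref{apriori}) and Lemma \ref{top}. Moreover $D_{g_0}g_j$ is a sum of products of at least two of $g_1,\dots,g_{j-1}$, of total weight $j$, each containing one $\zeta$-derivative of some $g_i$, $i\ge0$. The bounds on the derivatives thus follow by induction from (\ref{lower}) and Lemma \ref{disc}(a).

Let $P=\zeta$ or $P=1$. Take a Jacobi field $\xi_0=Pe+\cO(\tau)$ along $g_0$ as in Lemma \ref{disc}(b). Solve successively for $\xi_1,\dots,\xi_k$, vanishing at $0$, so that $\xi_s=\sum s^j\xi_j$ satisfies the linearized equation along $g_s$ modulo $s^{k+1}$. By Lemma \ref{disc}(a), the $\xi_j$ obey the bounds (\ref{coeff}). So do the Taylor coefficients of the functions $\xi^l_s=\sigma^l(\xi_s)$. Since $F$ is pseudo-holomorphic,
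\begin{equation}\label{Xi}
\Xi_s=dF(\xi_s)=\sum_l\xi^l_s\,(F_*e_l)(u_s)
\end{equation}
satisfies the linearized equation along $u_s$ modulo $s^{k+1}$.

Let $\Xi_j$ be its Taylor coefficients. For $j<k$, Lemma \ref{top} and (\ref{lower}) give a pointwise bound, and then Lemma \ref{disc}(a) gives $\Xi_j\in\cO(\delta_0\mu_0)$ in the chart of $M'$. The expression $D_{u_0}\Xi_k$ is linear in these $\Xi_j$ and their first derivatives. Hence there is $c\in\cO(\delta_0\mu_0)$, with $c(0)=0$, such that $k!(\Xi_k+c)$ is a Jacobi field. We call it $\eta$ if $P=\zeta$, and $\tilde\eta$ if $P=1$. As $\delta_0m_1\to0$, the term $c$ contributes only $o(\mu_0)d^{-1/4}$ in the norm $\|\cdot\|$.

In the coefficient of $s^k$ in (\ref{Xi}), consider a term containing $\nabla^ie_l$ with $i<k$. By (\ref{apriori}), its norm is $O(m_{i+1}m_{k-i}d^{-1/4})$. This is $o(\mu_0)d^{-1/4}$, by (\ref{lower}) and (\ref{small}). Therefore
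\begin{equation}\label{main}
k!(\Xi_k+c)=\sum_l\xi_0^l\,\nabla^ke_l(u_1,\dots,u_1)+o(\mu_0)d^{-1/4}.
\end{equation}
For the same reason, Leibniz's rule gives $\nabla^ke=\sum\sigma^l(e)\nabla^ke_l+o(\mu_0)$. Since $q\le\mu$, formula (\ref{main}) yields (\ref{j3}) and the first bound in (\ref{j2}).

If $P=\zeta$, then $\xi_s(0)=0$, so $\partial_x\Xi_s(0)=\sum\partial_x\xi_s^l(0)\,(F_*e_l)(u_s(0))$. The same expansion, with $\partial_x\xi_0(0)=e+O(\tau)$, gives (\ref{j1}). Finally,
$$d\rho'_{u_s}(\Xi_s)=\sum_l\xi_s^l\,\omega_{e_l}(u_s).$$
By (\ref{omega0}), (\ref{coeff}) and Lemma \ref{top}, the coefficient of $s^k$ on the right is $O(\delta_0\mu_0d^{-1/4})$. On the left it equals $d\rho'(\Xi_k)$ plus terms involving $\Xi_j$ with $j<k$, which satisfy the same bound. So does $c$. This completes the proof of (\ref{j2}).
\end{proof}

\subsection{Inflating a point}
\begin{prop}\label{inflate}
There is $c_1>0$, independent of $\Lambda$ and $K$, such that for small $\ve$ some admissible disc $u$ satisfies
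$${\rm(A)}\quad\|u_x(0)\|\ge c_1\tau\qquad\text{or}\qquad{\rm(B)}\quad\sup_{\D_{r-d_0}}|\psi\circ u-\psi_0|\ge\tfrac12 .$$
\end{prop}

\begin{proof}
Fix $\ve$, and put $\theta=c_2\tau$ with $c_2$ a small constant. Let $h>0$ be very small, and start from the constant disc $u^0=x_0$ on $\D_1$. Given an admissible disc $u^j$ on $\D_{1-jh}$, let $\eta^j$ be its Jacobi field from Proposition \ref{jacobi}. Lemma \ref{disc}(a) and (c), applied in $M'$, give a disc
$$u^{j+1}=u^j+h\theta\mu_0^{-1}\eta^j+O(h^{3/2})\quad\text{on }\D_{1-(j+1)h},$$
centered at $x_0$. The increment is $O(h^{3/4})$. So the increments of $z$, $w$ and $\delta'$ equal their linear parts up to $O(h^{3/2})$, with constants depending on $x_0$ but not on $h$.

A point of $\D_{1-jh}$ is at distance at least $(j-i)h$ from the boundary of the domain of $u^i$. As
$$\sum_{i<j}h\,\big((j-i)h\big)^{-1/4}\le\tfrac43\qquad(jh\le1),$$
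the bounds (\ref{j2}) show that the total changes of $z$, $w$ and $\delta'/\delta_0$ are at most $C\theta+O(h^{1/2})$. The first two conditions of admissibility therefore persist, if $c_2$ and $h$ are small.

Stop as soon as (B) holds or $jh\ge1/4$. Since each step changes $\psi\circ u$ by $O(h^{3/4})$, the last disc is still admissible. If $jh\ge1/4$, summing (\ref{j1}) gives
$$u^j_x(0)=jh\theta\big(Z_0/\mu_0+O(\tau)\big)+O(h),$$
which implies (A).
\end{proof}

\section{Proofs of the theorems}
\subsection{Proof of Theorem \ref{T2}}
Only sufficiency needs proof. We keep the setting of Section 4, and show that $S\to\infty$ is impossible for suitable $\Lambda$ and $K$.

Let $u$ be given by Proposition \ref{inflate}. Put $\varrho=1/4$ in case (A), and $\varrho=r-d_0/2$ in case (B). Below, the constants $C_*$ and $c_*$ are independent of $K$ and $\ve$. They may depend on $\Lambda$ in case (B) only. Let
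$$I=\frac1{2\pi}\int_0^{2\pi}\psi\big(u(\varrho e^{i\theta})\big)\,d\theta-\psi_0 .$$

Consider $\tilde\eta$ as a Jacobi field along $(z\circ u,w\circ u)$. In a complex frame of $M\times M'$, it satisfies $|\partial_{\bar\zeta}\tilde\eta|\le C_*\tau\mu_0$ on $\D_\varrho$. It is therefore within $C_*\tau\mu_0$ of a holomorphic map $f$. We measure $f$ by the Hermitian norm at $x_0$, which differs from the norm along $u$ by a factor $1+O(\tau)$. By admissibility, $\mu\circ u\le(1+C\tau)\mu_0e^{\psi_0-\psi\circ u}$. So (\ref{j3}) gives
$$|f(0)|\ge(1-C_*\tau)\mu_0,\qquad|f|\le(1+C_*\tau)\mu_0e^{\psi_0-\psi\circ u}\quad\text{on }\D_\varrho .$$
Since $\log|f|$ is subharmonic, we conclude that
\begin{equation}\label{upper}
I\le C_*\tau .
\end{equation}

On the other hand, $K\tau$ is small, so $Ke^{K\vp}\approx b$ along $u$. Hence
$$\triangle(\psi\circ u)\gtrsim b\,\|u_x\|^2+\frac Kb\,|\nabla(\psi\circ u)|^2 .$$
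In case (A), (\ref{cauchy}) shows that $\|u_x\|\ge c_1\tau/2$ on a disc of fixed radius about $0$. Green's formula then gives $I\ge c_*b\tau^2=c_*\Lambda\tau$. We fix $\Lambda$ so large that this contradicts (\ref{upper}).

In case (B), the function $\psi\circ u-\psi_0$ vanishes at $0$, and its supremum norm on $\D_{r-d_0}$ is at least $1/2$. By (\ref{cauchy}) and $b\tau=\Lambda$, its $\mathcal{C}^2$ norm on $\D_\varrho$ is at most $C_*$. So its gradient is at least $c_*$ on a disc of radius $c_*$ contained in $\D_{r-3d_0/4}$. Thus $I\ge c_*K/b=c_*K\tau/\Lambda$, which contradicts (\ref{upper}) for large $K$.

Hence $S$ is bounded as $\ve\to0$, and Lemma \ref{top} shows that $F$ and $G$ are $\mathcal{C}^\gamma$. Starting from any positive exponent, finitely many steps of type (a) in (\ref{cases}) lead beyond $7/8$. A step of type (b) gives $9/8$, and steps of type (c) then reach every exponent. So $F$ and $G$ are smooth up to the boundary, and their extensions are inverse to each other.\hfill$\square$

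\subsection{Proof of Theorem \ref{T1} and of the corollaries}
Theorem \ref{T1} follows from Proposition \ref{holder} and Theorem \ref{T2}.

For Corollary \ref{C1}, take a disc through $x\in D$ in any direction, of radius $c\delta(x)$, and rescale it to a disc $u$ on $\D$. For small $c$, (\ref{cauchy}) shows that the type condition of $D'$ applies to $F\circ u$. Thus
$$\big(\delta(x)|dF_x|\big)^m\lesssim\sup\{\delta'(y):\ \delta(y)\le2\delta(x)\}.$$
By properness, $\delta|dF|\to0$ at the boundary, and likewise $\delta'|dG|\to0$. Proposition \ref{dist}, applied to $G$, gives $\delta'\lesssim\delta^{1/2}$. The inequality above then yields $|dF|\lesssim\delta^{\frac1{2m}-1}$. So $F$, and by symmetry $G$, is H\"older continuous, and Theorem \ref{T2} applies.

For Corollary \ref{C2}, choose a collar of $\partial D'$ in $D'$ which contains no critical value. Its preimage is a one-sided neighborhood of $\partial D$, on which $F$ is a finite covering. This covering extends over a two-sided collar of $\partial D'$, and $J'$, $\rho'$ and the strictly plurisubharmonic function lift to it. Then $F$ lifts to a pseudo-biholomorphism between one-sided neighborhoods of two compact hypersurfaces. All our arguments take place in such neighborhoods. So the lift extends smoothly, and so does $F$.\hfill$\square$

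\end{document}
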